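\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem*}{Main result}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vrl}[2]{\mathbf{VR}_<(#1;#2)}
\newcommand{\vrq}[2]{\mathbf{VR}_\leq(#1;#2)}

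\begin{document}
\title[Vietoris--Rips complexes of spheres]{The Vietoris--Rips complexes of a sphere up to the first accumulation scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adamaszek and Adams determined the homotopy types of the Vietoris--Rips complexes of the circle. We extend their theorem to the sphere $S^n$ at all scales $r\leq\arccos(-1/n)$, which for $n=1$ is the whole range. Up to homotopy, the complex is obtained from $S^n$ by attaching one disc bundle for each congruence class of anti-self-polar polytopes of diameter less than $r$. We classify these polytopes by an explicit recursive construction. In particular, the first new homotopy type is the join $S^n*\SO(n+1)/A_{n+2}$. It appears after the scale $\arccos(-1/(n+1))$ and persists exactly up to the scale $\arccos(-1/(n-2+\sqrt5))$.
\end{abstract}
\maketitle

\section{Introduction}

The Vietoris--Rips complex $\vrl{M}{r}$ of a metric space $M$ consists of the finite subsets of diameter less than $r$. For a closed Riemannian manifold it recovers the homotopy type of $M$ when $r$ is small \cite{Hausmann}. Adamaszek and Adams \cite{AA} followed the complex of the unit circle through all scales and proved that
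\begin{equation}\label{eq:circle}
\vrl{S^1}{r}\simeq S^{2l+1}\quad\text{for }\tfrac{2\pi l}{2l+1}<r\leq\tfrac{2\pi(l+1)}{2l+3}.
\end{equation}
The transitions occur at the diameters of the regular odd polygons, and they accumulate at $\pi$.

Much less is known for the unit sphere $S^n$ with its geodesic metric; see \cite{ABV} for a survey. Put
$$\zeta_j=\arccos\Big(\frac{-1}{j+1}\Big),\qquad \xi_n=\arccos\Big(\frac{-1}{n-2+\sqrt5}\Big),$$
so that $\zeta_n<\xi_n<\zeta_{n-1}$. Lim, M\'emoli and Okutan \cite{LMO} showed that $\vrl{S^n}{r}\simeq S^n$ for $r\leq\zeta_n$. For $n=2$ the next homotopy type follows from their work and that of Katz \cite{Katz91}. Adamaszek, Adams and Frick \cite{AAF} identified the metric thickening of $S^n$, at the single scale $\zeta_n$, with the join $S^n*\SO(n+1)/A_{n+2}$. Lim, M\'emoli and Wang \cite{LMW} recently constructed odd maps in both directions between the thickening and this join on a short interval after $\zeta_n$.

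The work closest to ours is by M\'emoli and Wang \cite{MW}. They prove that the homotopy type can change only at stationary values of the diameter function, and that on $S^n$ these values first accumulate at $\zeta_{n-1}$. Their criterion does not say whether a change occurs, or what it is. To our knowledge, no homotopy type of $\vrl{S^n}{r}$ with $\zeta_n<r\leq\pi$ has been identified for $n\geq3$, apart from the contractible one at $r=\pi$, and the second critical scale was not known.

We describe every change below $\zeta_{n-1}$. The role of the odd polygons is taken by the \emph{anti-self-polar} sets $Y\subseteq S^n$, the vertex sets of the strongly self-dual polytopes of Lov\'asz \cite{Lovasz}. Let $G_Y\subseteq\OO(n+1)$ be the symmetry group of $Y$ and $\Delta^Y$ the simplex with vertex set $Y$. The \emph{handle} of $Y$ is the disc bundle
$$H_Y=\OO(n+1)\times_{G_Y}\Delta^Y,$$
that is, the continuous family of all simplices congruent to $Y$.

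\begin{theorem*}[Theorems~\ref{thm:classify}, \ref{thm:handles}, \ref{thm:join}, \ref{thm:closed}]
Let $n\geq1$.
\begin{itemize}
\item[(a)] For $0<r\leq\zeta_{n-1}$ the complex $\vrl{S^n}{r}$ is homotopy equivalent to a space obtained from $S^n$ by attaching, in order of increasing diameter, one handle $H_Y$ along its boundary for each congruence class of anti-self-polar sets $Y$ with $\diam Y<r$. These sets are exactly the ones produced by Definition~\ref{def:moves}. There are finitely many classes if $r<\zeta_{n-1}$.
\item[(b)] For $0<r<\zeta_{n-1}$ the complex $\vrq{S^n}{r}$ is homotopy equivalent to $\vrl{S^n}{r}$ with one cell of dimension $|Y|-1$ attached for each anti-self-polar set $Y$ of diameter exactly $r$.
\item[(c)] There are homotopy equivalences
\begin{align*}
\vrl{S^n}{r}&\simeq S^n*\tfrac{\SO(n+1)}{A_{n+2}}\quad\text{if }\zeta_n<r\leq\xi_n,\\
\vrq{S^n}{r}&\simeq\begin{cases}\bigvee^{\mathfrak c}S^{n+1}&\text{if }r=\zeta_n,\\ S^n*\frac{\SO(n+1)}{A_{n+2}}&\text{if }\zeta_n<r<\xi_n,\end{cases}
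\end{align*}
where $\mathfrak c$ is the cardinality of the continuum. The homotopy type of $\vrl{S^n}{r}$ changes immediately after $\xi_n$.
\end{itemize}
\end{theorem*}

Since $\zeta_0=\pi$, part (a) covers all scales for the circle, and we deduce \eqref{eq:circle} from it in Corollary~\ref{cor:circle}. For $n\geq2$ it covers infinitely many transitions, but not the scales above $\zeta_{n-1}$.

The main step is the classification of the configurations whose diameter cannot be decreased. For $n=2$, Katz \cite{Katz89} proved that below $2\pi/3$ they are anti-self-polar, that they are local minima, and that each component of the relevant configuration space contains one of them up to congruence. Many examples appear in \cite{KMW}. We prove these statements in all dimensions, by showing that each such configuration contains $n+1$ mutually diametral points and grows from them one point at a time. The passage from spaces of ordered tuples to Vietoris--Rips complexes follows the strategy of \cite{MW}.

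\subsection*{Contents of the paper}
Section~\ref{sect:prelim} fixes notation and translates the problem into one about cones. Section~\ref{sect:bases} contains the basic inequalities. We construct anti-self-polar sets in Section~\ref{sect:moves} and prove in Section~\ref{sect:classify} that the construction gives all extremal sets. In Section~\ref{sect:rigid} we show that they are rigid and find the two smallest. Sections~\ref{sect:open} and~\ref{sect:closed} treat the complexes $\mathbf{VR}_<$ and $\mathbf{VR}_\leq$.

\section{Preliminaries}\label{sect:prelim}

\subsection*{Simplicial complexes}
The complex $\vrq{M}{r}$ is defined like $\vrl{M}{r}$, with diameter at most $r$. Complexes are identified with their realizations. We write $\|\cC_\bullet\|$ for the realization of a semi-simplicial space. A levelwise weak equivalence induces a weak equivalence of realizations \cite[Theorem~2.2]{ERW}. The spaces we compare have the homotopy types of CW complexes, so weak equivalences between them are homotopy equivalences.

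\subsection*{Finite subsets of the sphere}
The following terms are taken from \cite{Katz89,KMW}.

\begin{definition}
Let $X\subseteq S^n$ be finite, of diameter $d\in(0,\pi)$. Two points of $X$ are \emph{neighbors} if their distance is $d$. A point $x$ is \emph{held} if there are weights $w_y\geq0$ on its neighbors, not all zero, with $\sum w_yy\in\RR x$. The set $X$ is \emph{pointwise extremal} if all its points are held, and \emph{taut} if $0\in\conv X$. It is \emph{anti-self-polar} if $d>\pi/2$ and
$$\conv X=\{z\in\RR^{n+1}: z\cdot x\geq\cos d\ \text{ for all }x\in X\}.$$
\end{definition}

For a held point we necessarily have
\begin{equation}\label{eq:held}
\textstyle\sum w_yy=(\sum w_y)\cos d\cdot x.
\end{equation}
By Gordan's theorem of the alternative, a point that is not held can be moved so that its distances to all its neighbors decrease.

\begin{lemma}\label{lem:easy}
A pointwise extremal set is taut. An anti-self-polar set is pointwise extremal, and it is \emph{maximal}: adding any point of $S^n$ increases its diameter.
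\end{lemma}
\begin{proof}
If $X$ is not taut, choose $c$ with $x\cdot c>0$ on $X$. Then \eqref{eq:held} fails at a point minimizing $x\cdot c$. If $X$ is anti-self-polar and $x\in X$, then $(\cos d)x\in\conv X$. Taking the product with $x$ shows that only neighbors of $x$ occur in such a convex combination. Maximality holds because $S^n\cap\conv X=X$.
\end{proof}

\subsection*{The lift}
Fix $d\in(\pi/2,\zeta_{n-1})$ and define $\eps>0$ by $\cos d=-1/(n+\eps)$. Put $\chi=n+1+\eps$, and in $\RR^{n+2}$ let
$$e=(0,\sqrt\chi),\qquad \hat x=\chi^{-1/2}\big(\sqrt{\chi-1}\,x,\,1\big),\qquad \Sigma=\{y: |y|=1=y\cdot e\}.$$
The \emph{lift} $x\mapsto\hat x$ identifies $S^n$ with $\Sigma$, and $\hat x\cdot\hat x'=((\chi-1)\,x\cdot x'+1)/\chi$. Thus $\diam X\leq d$ means that all products of points of $Y=\hat X$ are nonnegative, and $X$ is taut if and only if $e\in\cone Y$. When $\diam X=d$, we have moreover:
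\begin{itemize}
\item neighbors are orthogonal pairs;
\item by \eqref{eq:held}, $y$ is held if and only if $e-y$ is a nonnegative combination of its neighbors;
\item if $\cone Y$ equals its dual cone, then $X$ is anti-self-polar (intersect with the hyperplane $y\cdot e=1$).
\end{itemize}
We use the same terminology for a set and its lift.

\section{Bases}\label{sect:bases}

In this section $Y\subseteq\Sigma$ is a finite set with nonnegative products. A \emph{basis} is a set $B\subseteq Y$ of $n+2$ points with $e\in\cone B$.

\begin{lemma}\label{lem:basis}
If $e=\sum\mu_yy$ with all $\mu_y\geq0$, then $\sum\mu_y=\chi$ and all $\mu_y\leq1$. Hence $Y$ is taut if and only if it contains a basis, and then $\eps\leq1$. A basis is linearly independent, its \emph{weights} $\mu_y$ are positive, $\sum(1-\mu_y)=1-\eps$, and any two weights add up to more than $1$.
\end{lemma}
\begin{proof}
The first claims follow by taking products with $e$ and with $y$. So at least $n+2$ coefficients are positive in every such representation. The rest follows from Carath\'eodory's theorem and $\chi=n+1+\eps$.
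\end{proof}

In particular, taut sets have diameter at least $\zeta_n$, which is Jung's theorem. Let $B$ be a basis and $z\in Y\setminus B$. Write $z=\sum c_bb$, so that $\sum c_b=1$. If $b$ maximizes $c_b/\mu_b$, then $(B\setminus\{b\})\cup\{z\}$ is a basis. We then say that $z$ \emph{replaces} $b$.

\begin{lemma}\label{lem:exchange}
If $W\cup\{x\}$ and $W\cup\{y\}$ are bases, where $|W|=n+1$, then $x\cdot y>0$.
\end{lemma}
\begin{proof}
Let $\mu$ be the weights of the first basis. For $b\in W$ we have $1=b\cdot e\geq\mu_b+\mu_x\,b\cdot x$. Summing gives $\mu_x\sum_Wb\cdot x\leq\sum_W(1-\mu_b)=\mu_x-\eps$, so $\sum_Wb\cdot x<1$. The weights of the second basis are at most $1$, so $1=x\cdot e\leq\sum_Wb\cdot x+x\cdot y$.
\end{proof}

A held point $x$ lies in a basis whose other points are neighbors of $x$, by Carath\'eodory's theorem in $x^\perp$. We call it a \emph{holding basis} of $x$. In it $x$ has weight $1$.

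Let $\sigma>0$ be the least distance from $e$ to a cone spanned by at most $n+1$ points of $Y$. The cone of any basis contains the ball of radius $\sigma$ about $e$, since its boundary consists of such cones. Separation statements like the next one appear in \cite{Katz89} for $n=2$ and in \cite{MW}.

\begin{lemma}\label{lem:sep}
Let $B$ be a holding basis of $x$, and let $z\in Y\setminus\{x\}$.
\begin{itemize}
\item[(a)] If $z\notin B$, then $z$ does not replace $x$.
\item[(b)] $x\cdot z\leq(1-\sigma^2)/(1+\sigma^2)$.
\item[(c)] If $B=Q\cup\{x,w\}$ and $z\perp Q$, then $Q\cup\{x,z\}$ is a basis.
\end{itemize}
\end{lemma}
\begin{proof}
Let $N=B\setminus\{x\}$ and $s=x\cdot z\in[0,1)$, and write $z=sx+\sum_Nc_bb$. Then $\sum_Nc_b\,z\cdot b=1-s^2$ and $\sum_N\mu_b\,z\cdot b=1-s$. Hence $\max_Nc_b/\mu_b\geq1+s>s$, which is (a).

Let $u=(z-sx)/\sqrt{1-s^2}$. The point $e-\sigma u$ lies in $\cone B$ and has $x$-coefficient $1$. So $z\cdot(e-\sigma u-x)\geq0$, that is, $1-s\geq\sigma\sqrt{1-s^2}$. This is (b).

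In (c) we may assume $z\neq w$. By (a) and Lemma~\ref{lem:exchange}, $z$ can only replace $w$.
\end{proof}

\section{Constructing anti-self-polar sets}\label{sect:moves}

Self-dual cones can be grown from an orthant in a hyperplane; compare \cite{BF}. The following version keeps all generators on $\Sigma$.

\begin{definition}\label{def:moves}
Let $0<\eps\leq1$. Choose an orthonormal basis $v_0,\dots,v_n,\eta$ of $\RR^{n+2}$ with $e=v_0+\dots+v_n+\sqrt\eps\,\eta$. Mark the points $v_i\in\Sigma$ and put
$$p_i=q_i=v_i\quad(0\leq i\leq n),\qquad\alpha=-\eta,\qquad\beta=\eta.$$
An \emph{upper move at $i$} is available if $\Sigma$ contains a point $x=ap_i+b\beta$ with $a,b>0$. It marks $x$, changes $p_i$ to $x$, and changes $\alpha$ to
$$\alpha'=\alpha+\lambda q_i,\qquad\lambda=\frac{b}{a\,p_i\cdot q_i}.$$
A \emph{lower move} is defined by interchanging $p$ with $q$ and $\alpha$ with $\beta$. If after finitely many moves $\alpha$ or $\beta$ is a positive multiple of a point $u\in\Sigma$, we may mark $u$ and stop. The marked points then form a \emph{completed set}.
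\end{definition}

The point $x$ is unique. It is proportional to $p_i+s\beta$, where $s=2(e-p_i)\cdot\beta/(|\beta|^2-(e\cdot\beta)^2)$. So a completed set is specified by a word of moves together with a solution $\eps$ of an algebraic equation, $|\beta|=e\cdot\beta$ or $|\alpha|=e\cdot\alpha$.

\begin{example}
With no moves we can stop only when $\eps=1$, and we get the regular simplex. For $n=2$, the upper moves at $0,1,2$ give $\alpha=s(v_0+v_1+v_2)-\eta$ with $s=2\sqrt\eps/(1-\eps)$. We can stop when $(1-\eps)^3=12\eps(1+\eps)$. This gives the seven-point stack of \cite{Katz89}, called $B_2$ in \cite{KMW}.
\end{example}

\begin{proposition}\label{prop:selfdual}
Every completed set is anti-self-polar.
\end{proposition}
\begin{proof}
The following properties hold initially and are preserved by each move:
$$p_i\cdot q_j=0\ \ (i\neq j),\qquad p_i\cdot q_i>0,\qquad\alpha\cdot p_i=\beta\cdot q_i=0,\qquad\alpha\cdot\beta=-1,$$
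and the marked points have nonnegative products with one another, with $\alpha$ and with $\beta$. So the cone $K$ of the completed set lies in its dual $K^*$.

Suppose $z\in K^*\setminus K$. We claim that $z\cdot\alpha<0$ or $z\cdot\beta<0$ at every stage. Initially this holds because a vector of $K^*$ orthogonal to $\eta$ lies in $\cone\{v_i\}$. Suppose an upper move has $z\cdot\alpha<0\leq z\cdot\alpha'$. Write $z=\sum a_jp_j+cx$, using the points $p_j$ from before the move. The products with $\alpha$, with $\alpha'$, and with $q_j$ give respectively $c>0$, $a_i\geq0$, and $a_j\geq0$ for $j\neq i$. So $z\in K$, a contradiction. Lower moves are symmetric, and the claim follows.

At the end, say $u$ is a multiple of $\beta$. Then $z\cdot\beta\geq0$, so $z\cdot\alpha<0$. Writing $z=\sum a_jp_j+cu$, we again find that all coefficients are nonnegative. Hence $K^*=K$.
\end{proof}

\section{Classification of extremal sets}\label{sect:classify}

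\begin{theorem}\label{thm:classify}
For a finite set $X\subseteq S^n$ with $0<\diam X<\zeta_{n-1}$, the following are equivalent.
\begin{itemize}
\item[(a)] $X$ is pointwise extremal.
\item[(b)] $\diam X>\pi/2$ and the lift of $X$ is a completed set.
\item[(c)] $X$ is anti-self-polar.
\end{itemize}
\end{theorem}

Only (a)$\Rightarrow$(b) remains to be proved. Let $X$ be pointwise extremal. It is taut, so its diameter $d$ is at least $\zeta_n$. Let $Y$ be its lift.

\subsection*{The closest cone}
Holding bases show that $\sigma\leq1$. Choose a point $\sum\nu_iv_i$ at distance $\sigma$ from $e$, where the $v_i$ are at most $n+1$ linearly independent points of $Y$ and $\nu_i>0$. By minimality
$$e=\textstyle\sum\nu_iv_i+\sigma\eta$$
for a unit vector $\eta$ orthogonal to all $v_i$. Products with $v_i$ and with $e$ give
$$\delta_i:=1-\nu_i=\textstyle\sum_{j\neq i}\nu_j\,v_i\cdot v_j\geq0,\qquad\sum\nu_i=\chi-\sigma^2>n.$$
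So there are exactly $n+1$ points, $T=\{v_0,\dots,v_n\}$, and $\sum\delta_i=\sigma^2-\eps$. We will learn only at the end of the proof that $T$ is orthonormal. Define linear coordinates by $y=\sum c_i(y)v_i+t(y)\eta$.

\begin{lemma}\label{lem:margin}
Let $y,y'\in Y\setminus T$. Then $c_i(y)<\nu_i$ for all $i$, and $t(y)\neq0$. If $t(y)$ and $t(y')$ have the same sign, then $y\cdot y'>0$.
\end{lemma}
\begin{proof}
Put $t=t(y)$, $f_i=y\cdot v_i$ and $g_i=c_i(y)/\nu_i$. By Lemma~\ref{lem:sep}(b), $0\leq f_i\leq S:=(1-\sigma^2)/(1+\sigma^2)$. Let $M=\max(0,\max g_i)$ and $m=\max(0,-\min g_i)$. We have
$$f_i=\nu_ig_i+\textstyle\sum_{j\neq i}(\nu_j\,v_i\cdot v_j)g_j,$$
where the coefficients in the sum are nonnegative and add up to $\delta_i$. Evaluating at a maximum and a minimum of $g$ gives indices $i\neq k$ with
$$\nu_iM-\delta_im\leq S,\qquad\nu_km\leq\delta_kM.$$
(If $M=0$ or $m=0$, the corresponding inequality holds for every index.) Equivalently, $M\leq S+\delta_i(M+m)$ and $m\leq\delta_k(M+m)$. Since $\delta_i+\delta_k\leq\sigma^2-\eps$, it follows that
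\begin{equation}\label{eq:Mm}
M+m\leq\frac{S}{1-\sigma^2+\eps}<\frac1{1+\sigma^2},\qquad m<\frac{\sigma^2}{1+\sigma^2}.
\end{equation}
In particular $M<1$, which is the first claim.

Let $F=\sum\nu_if_i=1-\sigma t\geq0$. We show that $t^2>mF$, which gives $t\neq0$. If $t<-\sigma$, this follows from the bound on $m$ in \eqref{eq:Mm}. If $t\geq-\sigma$, then $F\leq1+\sigma^2$, so $(M+m)F<1$. As $1-t^2=\sum c_i(y)f_i\leq MF$, we again get $t^2>mF$.

Now let $t'$ and $F'$ be the corresponding numbers for $y'$. Assume $tt'>0$ and, by symmetry, $|t|\leq|t'|$. If $FF'=0$, then one of the two points is orthogonal to $T$, and $y\cdot y'=tt'>0$. Otherwise
$$y\cdot y'\geq tt'-mF'>tt'-\frac{t^2F'}{F}=\frac{t(t'-t)}{F}\geq0.\qedhere$$
\end{proof}

Call $y\in Y\setminus T$ \emph{upper} if $t(y)>0$ and \emph{lower} if $t(y)<0$. These are the two \emph{sides}, and points on the same side are never neighbors. Define the \emph{height} of $y$ to be $t(y)-\sigma/2$ if $y$ is upper, and $|t(y)|+\sigma/2$ if $y$ is lower. Order $Y\setminus T$ by height, breaking ties arbitrarily. The words \emph{earlier} and \emph{later} refer to this order, with $T$ placed first.

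\begin{lemma}\label{lem:onelater}
Suppose $y\notin T$ is the only point of its side in a basis $B$. Then $B$ contains at most one point later than $y$.
\end{lemma}
\begin{proof}
We use $\sum_B\mu_bt(b)=\sigma$ and the fact that any two weights add up to more than $1$. Let $y$ be upper. Then the sum of $\mu_w|t(w)|$ over the lower points of $B$ is at most $t(y)-\sigma$. A later point $w$ has $|t(w)|\geq t(y)-\sigma$ and $|t(w)|>0$, so there cannot be two of them. Let $y$ be lower. Then the sum of $\mu_wt(w)$ over the upper points is at most $|t(y)|+\sigma$, while a later point has $t(w)\geq|t(y)|+\sigma$.
\end{proof}

\begin{lemma}\label{lem:first}
The first point of $Y\setminus T$ is upper.
\end{lemma}
\begin{proof}
Suppose the first point $x$ is lower. Every basis contains an upper point, since $t(e)>0$. By Lemma~\ref{lem:onelater}, a holding basis of $x$ has the form $Q\cup\{x,w\}$ with $Q=T\setminus\{v_i\}$. Substitute $x$ for $v_i$ in $\sum\nu_jv_j$. This lowers the squared distance from $e$ by $2\nu_i\sum_{j\neq i}\nu_j\,v_i\cdot v_j$. By minimality of $\sigma$ we get $v_i\perp Q$. Now Lemma~\ref{lem:sep}(c) shows that $T\cup\{x\}$ is a basis, although it has no upper point.
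\end{proof}

\subsection*{The induction}
We process the points of $Y\setminus T$ in order, counting those of $T$ as already processed. We maintain processed points $p_i,q_i$ and vectors $\alpha,\beta$, starting from $p_i=q_i=v_i$ and $\beta=-\alpha=\eta$. They will be changed by the formulas of Definition~\ref{def:moves}. The index $i$ and the point $v_i$ are called \emph{idle} as long as $p_i=q_i=v_i$. The following statements hold initially and will be preserved.
\begin{itemize}
\item[(I1)] Each $p_i$ is upper or equals $v_i$, and each $q_i$ is lower or equals $v_i$. We have $p_i\cdot q_i>0$, and $p_i\cdot q_j=0$ for $i\neq j$ unless both indices are idle. Idle points are orthogonal to all processed points that are not idle.
\item[(I2)] We have $\alpha\cdot p_i=\beta\cdot q_i=0$ and $\alpha\cdot\beta=-1$. Processed points have nonnegative products with $\alpha$ and $\beta$.
\item[(I3)] An unprocessed upper point $y$ has $y\cdot\alpha<0$, and its processed neighbors are among the $q_i$. An unprocessed lower point $y$ has $y\cdot\beta<0$, and its processed neighbors are among the $p_i$.
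\end{itemize}

We note some consequences. By (I1) the matrix $(p_i\cdot q_j)$ is invertible, so the $p_i$ form a linear basis of $\alpha^\perp$ and the $q_i$ one of $\beta^\perp$. Also by (I1), the orthogonal projection of a vector $z$ to the span of the idle points is $\sum_{k\text{ idle}}c_k(z)v_k$. So $c_k(y)=0$ whenever $k$ is idle and $y$ is processed and not idle.

By (I3), all neighbors of an unprocessed upper point $y$ have nonpositive product with $\beta$. A holding basis of $y$ therefore gives the first inequality in
\begin{equation}\label{eq:far}
y\cdot\beta\geq e\cdot\beta>0.
\end{equation}
The second holds because $\beta$ is $\eta$ plus a nonnegative combination of points of $Y$. We will see that the first step, which is upper, produces a basis of processed points. From then on (I2) gives $e\cdot\alpha>0$, so $y\cdot\alpha\geq e\cdot\alpha>0$ for unprocessed lower points $y$. Thus the two sides are symmetric after the first step, and we state the arguments for one side only.

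\begin{lemma}\label{lem:idle}
Suppose that $i\neq k$ are idle and that $v_i$ has no unprocessed lower neighbor. Let $\rho\,(e-v_i)=\sum\lambda_yy$, where the sum is over the neighbors of $v_i$, where $\rho>0$, and where $\lambda_y\geq0$ for all $y$ that are not idle. Then $v_k$ is a neighbor of $v_i$ and $\lambda_{v_k}>0$.
\end{lemma}
\begin{proof}
Let $U$ be the set of unprocessed neighbors of $v_i$. Take the product with $\beta$, to which the idle points are orthogonal. By (I2) and \eqref{eq:far} we get $\sum_U\lambda_y\leq\rho$. Applying $c_k$ instead gives
$$\rho\nu_k=\lambda_{v_k}+\textstyle\sum_U\lambda_yc_k(y),$$
where $\lambda_{v_k}$ is read as $0$ if $v_k$ is not a neighbor. By Lemma~\ref{lem:margin} the last sum is less than $\rho\nu_k$.
\end{proof}

The lemma applies in particular to the weights of a holding basis of $v_i$.

\begin{proof}[Proof of Theorem~\ref{thm:classify}]
Let $x$ be the next unprocessed point, say upper.

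\emph{Case 1: $x$ is orthogonal to all $q_j$.} By \eqref{eq:far}, $x$ is a positive multiple of $\beta$. An unprocessed lower point would have negative product with $x$, so there is none. Then the $n+1$ neighbors in a holding basis of any unprocessed upper point are the $q_j$, so that point is $x$. Thus $x$ is the last point. By Lemma~\ref{lem:idle}, the remaining idle points are mutually orthogonal.

\emph{Case 2: $x\cdot q_i>0$ for some $i$.} By (I3) and Lemma~\ref{lem:onelater}, a holding basis of $x$ has the form $Q\cup\{x,w_0\}$, where $Q=Q(x)=\{q_j:j\neq i\}$ and $w_0$ is a later lower point. Any other later lower point cannot replace $x$, by Lemma~\ref{lem:sep}(a), nor a point of $Q$, by Lemma~\ref{lem:onelater}. So
\begin{equation}\label{eq:complete}
Q(x)\cup\{x,w\}\text{ is a basis for every later lower point }w.
\end{equation}

We claim that $Q\cup\{x,p_i\}$ is a basis too. If $i$ is not idle, then $p_i\perp Q$ and Lemma~\ref{lem:sep}(c) applies. If $i$ is idle, put $\theta=e\cdot\beta/x\cdot\beta\in(0,1]$ and write $e-\theta x=\sum\gamma_jq_j$. For $j$ not idle, $\gamma_j\,p_j\cdot q_j=1-\theta\,x\cdot p_j>0$. For $j$ idle, $\gamma_j=\nu_j-\theta c_j(x)>0$ by Lemma~\ref{lem:margin}. Since $q_i=p_i$, the claim follows. In the first step this is the promised basis of processed points.

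By the claim, \eqref{eq:complete} and Lemma~\ref{lem:exchange}, the point $p_i$ has no unprocessed lower neighbor. If $i$ is idle, Lemma~\ref{lem:idle} now shows that $v_i$ is orthogonal to the other idle points. So in all cases $p_i\cdot q_j=q_i\cdot p_j=0$ for $j\neq i$. The plane $Q^\perp$ is then spanned by $p_i$ and $\beta$, and $x=ap_i+b\beta$. Here $a>0$ since $x\cdot q_i>0$, and $b=-x\cdot\alpha>0$. We perform the upper move at $i$.

Statements (I1) and (I2) persist, and so do the statements about neighbors in (I3). It remains to show $y\cdot\alpha'<0$ for each later upper point $y$. Suppose not, and write $y=\sum a_jp_j+cx$, using the points $p_j$ from before the move. Let $J$ be the set of indices that are still idle after the move. The products with $\alpha$, $\alpha'$ and $q_j$ show that $c>0$ and that $a_j\geq0$ for all $j\notin J$. The projection of $y$ to the span of $\{v_j:j\in J\}$ is $\sum_Ja_jv_j$, and that of $e$ is $\sum_J\nu_jv_j$. Hence
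$$\textstyle\sum_Ja_j=\sum_J\nu_j\,y\cdot v_j\geq0,\qquad c+\sum_{j\notin J}a_j=1-\sum_Ja_j\leq1.$$
Since $0\leq t(p_j)\leq t(x)$ for all $j$, and $t(p_j)=0$ for $j\in J$, we get $t(y)\leq(1-\sum_Ja_j)\,t(x)$. But $y$ is later than $x$, so $\sum_Ja_j=0$. Then $y\perp v_j$ and $a_j=0$ for all $j\in J$. This makes the unit vector $y$ a convex combination of other unit vectors, which is impossible. The induction step is complete.

The last point falls under Case 1, as Case 2 produces a later point. Any two points of $T$ were shown to be orthogonal, either when the first of them ceased to be idle or in Case 1. Hence $\nu_i=1$ for all $i$ and $\sigma^2=\eps$, and $Y$ is a completed set.
\end{proof}

\section{Rigidity and the two smallest sets}\label{sect:rigid}

We keep the notation of Section~\ref{sect:classify}. A \emph{motion} of $Y$ assigns to each $y\in Y$ a vector $\dot y$ orthogonal to $y$ and $e$. It is \emph{trivial} if it comes from a skew-symmetric map that vanishes on $e$.

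\begin{proposition}\label{prop:rigid}
Let $Y$ be anti-self-polar with diameter less than $\zeta_{n-1}$. A motion with $\dot x\cdot y+x\cdot\dot y\geq0$ for all neighbors $x,y$ is trivial.
\end{proposition}
\begin{proof}
Let $R$ be the linear map sending a motion to the numbers $\dot x\cdot y+x\cdot\dot y$, indexed by the pairs of neighbors. Consider a motion in $\ker R$. The set $T\cup\{e\}$ is a linear basis, and the linear map with $v_i\mapsto\dot v_i$ and $e\mapsto0$ is skew-symmetric. After subtracting it, the motion vanishes on $T$. Each further point $x$ has $n$ earlier neighbors which together with $x$ and $e$ span $\RR^{n+2}$. By induction the motion is zero. So $\ker R$ consists of the trivial motions, and $R$ has rank $n|Y|-\binom{n+1}2$.

The earlier neighbors of $x\notin T$ are exactly the $n$ points of $Q(x)$, except that the last point $u$ has $n+1$. So the number of pairs of neighbors is
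$$\tbinom{n+1}2+n(|Y|-n-1)+1=\operatorname{rank}R+1.$$
Hence there are numbers $\omega_{xy}=\omega_{yx}$ on these pairs, not all zero, that annihilate the image of $R$. This means that for each $x$ there is a number $\rho_x$ with
\begin{equation}\label{eq:stress}
\textstyle\sum_y\omega_{xy}\,y=\rho_x(e-x).
\end{equation}
It suffices to show that all $\omega_{xy}$ can be taken positive, since the hypothesis then puts the motion in $\ker R$.

At $u$, the $\omega_{uy}$ are $\rho_u$ times the weights of its holding basis. At any other $x\notin T$, the set $Q(x)\cup\{e-x\}$ is linearly independent. So \eqref{eq:stress} determines the $\omega_{xq}$ with $q\in Q(x)$ from the $\omega_{xw}$ with $w$ later. If $\rho_u=0$, then working backwards shows that $\omega$ vanishes on all pairs not inside $T$, and then inside $T$ as well. So we may assume $\rho_u>0$. Each $x\notin T\cup\{u\}$ has at least one later neighbor $w$. For each such $w$, \eqref{eq:complete} shows that $e-x$ is a positive combination of $Q(x)\cup\{w\}$. Working backwards again, $\omega$ is positive on all pairs not inside $T$.

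Finally, take the points $v_i$ in the order in which they cease to be idle, with those that never do coming last. Consider the stage at which Lemma~\ref{lem:idle} was applied to $v_i$, say in its stated form. By induction, $\omega_{v_iy}>0$ for all neighbors $y$ that are not idle at that stage. All neighbors of $v_i$ have $y\cdot\beta\geq0$. Some neighbor has $y\cdot\beta>0$, because $v_i$ is held, and that neighbor is not idle. So $\rho_{v_i}>0$, and Lemma~\ref{lem:idle} gives $\omega_{v_iv_k}>0$ for all idle $k\neq i$.
\end{proof}

\begin{example}\label{ex:pyramid}
Let $A\subseteq\Sigma$ consist of $n-1$ orthonormal points. The projection of $e$ to $A^\perp$ has squared length $2+\eps$. So $\Sigma\cap A^\perp$ is the lift of $S^1$ with the same $\eps$. On this circle, orthogonal points subtend the angle $\varphi=\arccos(-1/(1+\eps))$. For $\eps=\sec\frac{\pi}{2k+1}-1$, let $P_k$ be the union of $A$ with a regular $(2k+1)$-gon on the circle. These are the iterated pyramids of \cite{Katz89,MW}. All their points are held, so they are anti-self-polar. The set $P_1$ is the regular simplex, $\diam P_2=\xi_n$, and $\diam P_k$ increases to $\zeta_{n-1}$.
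\end{example}

\begin{proposition}\label{prop:second}
Up to congruence, $P_1$ and $P_2$ are the only anti-self-polar subsets of $S^n$ of diameter at most $\xi_n$.
\end{proposition}
\begin{proof}
If the induction makes no move, then $\eps=1$ and $Y=P_1$. Otherwise it begins with an upper move, say at $0$, which marks a point $z$. The basis $T\cup\{z\}$ is not orthonormal, so $\eps<1$. The only points of $\Sigma$ orthogonal to $v_1,\dots,v_n$ are $v_0$ and $z$. So the next point $x$ is not the last one, and it comes from a move at another index, say $1$.

Put $A=\{v_2,\dots,v_n\}$. On the circle $\Sigma\cap A^\perp$ we obtain a path of three steps of angle $\varphi\in(2\pi/3,\pi)$. It is $z,v_1,v_0,x$ if $x$ is upper, and $v_0,v_1,z,x$ if $x$ is lower. Its ends subtend the angle $3\varphi-2\pi$. Since $\sigma^2=\eps$, Lemma~\ref{lem:sep}(b) bounds their product by $(1-\eps)/(1+\eps)$. This is the product of two points at angle $2\pi-2\varphi$. Hence $3\varphi-2\pi\geq2\pi-2\varphi$, so $\varphi\geq4\pi/5$ and $\diam Y\geq\xi_n$.

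If equality holds, the path consists of four vertices of a regular pentagon. Let $z'$ be the fifth. It is orthogonal to $A$ and to both ends of the path. So after the second move $z'$ is a positive multiple of $\alpha$ if $x$ is upper, and of $\beta$ if $x$ is lower. The point $x$ has a later neighbor $y$, and \eqref{eq:far} or its mirror image gives $y\cdot z'\geq e\cdot z'=1$. Thus $y=z'$ and $Y$ contains a copy of $P_2$, which is maximal.
\end{proof}

\section{Vietoris--Rips complexes of spheres}\label{sect:open}

Let $\cC_k(r)$ be the space of tuples $(x_0,\dots,x_k)\in(S^n)^{k+1}$ of diameter less than $r$, with repetitions allowed. Deleting coordinates makes $\cC_\bullet(r)$ a semi-simplicial space. A comparison like the following one is used in \cite{MW}; we include a short proof.

\begin{lemma}\label{lem:compare}
There is a zigzag of homotopy equivalences between $\|\cC_\bullet(r)\|$ and $\vrl{S^n}{r}$, natural in $r$.
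\end{lemma}
\begin{proof}
We use \cite[Theorem~A.3.1]{Lurie}: if $\{U(\tau)\}$ is a diagram of open subsets of a space $Z$, and for each $z\in Z$ the full subcategory $\{\tau:z\in U(\tau)\}$ is contractible, then $\hocolim U\to Z$ is a weak equivalence.

For a simplex $\tau$ of $\vrl{S^n}{r}$ let $U_k(\tau)=\{x\in\cC_k(r):\diam(\tau\cup x)<r\}$. For fixed $x$, the simplices $\tau$ with $x\in U_k(\tau)$ form a cone with apex $x_0$. So $\hocolim_\tau U_k(\tau)\simeq\cC_k(r)$. For fixed $\tau$, prepending a vertex of $\tau$ is an extra degeneracy, so $\|U_\bullet(\tau)\|$ is contractible. Hence both maps in
$$\|\cC_\bullet(r)\|\longleftarrow\hocolim_\tau\|U_\bullet(\tau)\|\longrightarrow\hocolim_\tau *$$
are equivalences. The last space is the barycentric subdivision of $\vrl{S^n}{r}$.
\end{proof}

Let $\cA_k(r)\subseteq\cC_k(r)$ consist of the tuples whose underlying set is a single point or is anti-self-polar.

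\begin{proposition}\label{prop:morse}
Let $0<r\leq\zeta_{n-1}$.
\begin{itemize}
\item[(a)] The inclusion $\cA_k(r)\hookrightarrow\cC_k(r)$ is a homotopy equivalence.
\item[(b)] Every tuple outside $\cA_k(r)$ is joined by a path in $\cC_k(r)$ to a tuple in $\cA_k(r)$ of strictly smaller diameter.
\item[(c)] For $b<\zeta_{n-1}$ there are finitely many congruence classes of anti-self-polar sets of diameter at most $b$.
\end{itemize}
\end{proposition}
\begin{proof}
The taut tuples form a closed subset of $\cC_k(r)$. It is also open, because a basis has the origin in the interior of its convex hull.

For a tuple that is not taut, let $c\in S^n$ be the direction of the point of its convex hull nearest to the origin. The tuple lies in the open hemisphere about $c$. Scaling the distance to $c$ along geodesics by a factor in $[0,1]$ is $1$-Lipschitz on this hemisphere. Since $c$ depends continuously on the tuple, these tuples deformation retract to the diagonal $S^n$.

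The group $\OO(n+1)$ acts freely on the taut tuples. Let $Z$ be the quotient manifold. On $Z$ consider $f=\max_{i<j}g_{ij}$, where $g_{ij}=-x_i\cdot x_j$. The sets $\{f\leq a\}$ with $a<-\cos r$ are compact. Call $g_{ij}$ \emph{active} where it equals $f$. Call a point \emph{stationary} if no tangent vector has negative derivative for all active $g_{ij}$.

At a stationary point, Gordan's theorem gives symmetric weights $\omega_{ij}\geq0$ on the active pairs, not all zero, with $\sum_j\omega_{ij}x_j\in\RR x_i$ for all $i$. The points that carry a positive weight form a pointwise extremal set of the same diameter as the tuple. By Theorem~\ref{thm:classify} this set is anti-self-polar. By maximality it is the whole underlying set.

Conversely, suppose the underlying set is anti-self-polar. We claim that every nonzero tangent vector of $Z$ strictly increases some active $g_{ij}$. Consider a velocity that increases none. Choose one label for each point of the set. By Proposition~\ref{prop:rigid} we may subtract a rotation so that the chosen labels do not move. Any other label, at a point $y$, then has a velocity with nonnegative products with the neighbors of $y$. A holding basis of $y$ forces this velocity to vanish. This proves the claim.

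In coordinates $z$ centered at such a point, we therefore have $f(z)\geq f(0)+\kappa|z|$ near $0$, for some $\kappa>0$. If $g_{ij}$ is active at a small $z\neq0$, then it is active at $0$, and
$$Dg_{ij}(z)\,z=f(z)-f(0)+O(|z|^2)>0.$$
So the stationary points are isolated, and near each of them the field $-z$ decreases all active functions. Near any other point a suitable constant field does so. A partition of unity gives a smooth vector field on $Z$ that equals $-z$ near each stationary point and strictly decreases $f$ elsewhere.

By compactness of the sublevel sets, every forward trajectory converges to a stationary point. This gives (b). The basins of attraction are open and disjoint. Each is contractible, since the flow moves any compact subset into a coordinate ball. Thus the preimage of a basin in $\cC_k(r)$ is homotopy equivalent to its stationary orbit, which proves (a).

For (c), Lemma~\ref{lem:sep}(b) with $\sigma^2=\eps$ gives $x\cdot x'\leq\hat x\cdot\hat x'\leq(1-\eps)/(1+\eps)$ for distinct points of an anti-self-polar set. So the sets in question have bounded size. For each $k$, a compact sublevel set contains finitely many stationary points.
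\end{proof}

Call $d<\zeta_{n-1}$ \emph{critical} if it is the diameter of an anti-self-polar set.

\begin{theorem}\label{thm:handles}
Let $0<r<r'\leq\zeta_{n-1}$.
\begin{itemize}
\item[(a)] If $r\leq\zeta_n$, then $\vrl{S^n}{r}\simeq S^n$.
\item[(b)] If $[r,r')$ contains no critical value, then $\vrl{S^n}{r}\hookrightarrow\vrl{S^n}{r'}$ is a homotopy equivalence.
\item[(c)] Suppose $[r,r')$ contains exactly one critical value $d$. Let $Y_1,\dots,Y_s$ represent the congruence classes of anti-self-polar sets of diameter $d$. Then $\vrl{S^n}{r'}$ is homotopy equivalent, relative to $\vrl{S^n}{r}$, to $\vrl{S^n}{r}$ with the handles $H_{Y_1},\dots,H_{Y_s}$ attached along their boundaries. In particular,
$$H_*\big(\vrl{S^n}{r'},\vrl{S^n}{r};\ZZ/2\big)\cong\bigoplus_jH_{*-|Y_j|+1}\big(\OO(n+1)/G_{Y_j};\ZZ/2\big)\neq0.$$
\end{itemize}
\end{theorem}
\begin{proof}
In (a) the space $\cA_k(r)$ is the diagonal, and in (b) we have $\cA_k(r)=\cA_k(r')$. Both statements follow from Lemma~\ref{lem:compare} and Proposition~\ref{prop:morse}(a).

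For (c), let $\cC'_k$ be the union of the components of $\cC_k(r')$ that meet $\cC_k(r)$. These form a semi-simplicial subspace. By Proposition~\ref{prop:morse}(a), the inclusion $\cC_k(r)\to\cC'_k$ is a homotopy equivalence. Put
$$\cE_k=\coprod_j\OO(n+1)\times_{G_{Y_j}}Y_j^{k+1},$$
and let $\partial\cE_k$ be the part where the tuple omits some point of $Y_j$. There is an evident map $\cE_\bullet\to\cC_\bullet(r')$. It sends $\partial\cE_\bullet$ into $\cC'_\bullet$. Indeed, a proper subset of $Y_j$ has diameter at most $d$, and by maximality it is not anti-self-polar of diameter $d$; now apply Proposition~\ref{prop:morse}(b). The map also identifies $\cE_k\setminus\partial\cE_k$ with $\cA_k(r')\setminus\cA_k(r)$. Hence
$$\cC'_\bullet\cup_{\partial\cE_\bullet}\cE_\bullet\longrightarrow\cC_\bullet(r')$$
is a levelwise homotopy equivalence. So $\|\cC_\bullet(r')\|$ is the homotopy pushout of $\|\cC'_\bullet\|\leftarrow\|\partial\cE_\bullet\|\to\|\cE_\bullet\|$.

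The realization of the tuples in a simplicial complex, with repetitions allowed, maps to that complex by a natural homotopy equivalence. We apply this to $\Delta^{Y_j}$ and $\partial\Delta^{Y_j}$ in the fibers over $\OO(n+1)/G_{Y_j}$. It identifies the pair $(\|\cE_\bullet\|,\|\partial\cE_\bullet\|)$, up to homotopy, with $\coprod_j(H_{Y_j},\partial H_{Y_j})$. The homology statement is the Thom isomorphism.
\end{proof}

By Proposition~\ref{prop:morse}(c), finitely many applications of the theorem reach any $r<\zeta_{n-1}$. So at these scales the complex has the homotopy type of a finite CW complex. The complex at $r=\zeta_{n-1}$ is the increasing union of the earlier ones. This proves part (a) of the main result.

\begin{theorem}\label{thm:join}
For $\zeta_n<r\leq\xi_n$ we have $\vrl{S^n}{r}\simeq S^n*\SO(n+1)/A_{n+2}$, and the inclusions between these complexes are homotopy equivalences. For $r$ slightly larger than $\xi_n$ the complex has a different homotopy type.
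\end{theorem}
\begin{proof}
By Proposition~\ref{prop:second}, the only handle attached below $\xi_n$ is that of the regular simplex. Its base is $F=\OO(n+1)/G_{P_1}=\SO(n+1)/A_{n+2}$. In the proof of Theorem~\ref{thm:handles}, the space $\cC'_\bullet$ now consists of the tuples that are not taut. The barycenter map $\|\cC'_\bullet\|\to\RR^{n+1}\setminus0$ is a homotopy equivalence, since its restriction to the diagonal is one. On $H_{P_1}$, the barycenter map followed by radial rescaling identifies each fiber with the unit ball. So $H_{P_1}\cong F\times D^{n+1}$, and the attaching map is the projection $F\times S^n\to S^n$. The resulting space is $S^n*F$.

The next handle is that of $P_2$, which has $n+4$ points. It has dimension $\dim F+n+3$, while $S^n*F$ has dimension $\dim F+n+1$. By Theorem~\ref{thm:handles}(c), the complex has nonzero mod $2$ homology in degree $\dim F+n+3$ just after $\xi_n$.
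\end{proof}

\begin{corollary}[\cite{AA}]\label{cor:circle}
The homotopy equivalences \eqref{eq:circle} hold.
\end{corollary}
\begin{proof}
A pointwise extremal subset of $S^1$ is invariant under rotation by its diameter, so it is a regular odd polygon. The handle of the $(2k+1)$-gon is a $D^{2k}$-bundle over a circle. It contributes one cell of dimension $2k$ and one of dimension $2k+1$. So $\vrl{S^1}{\pi}$ is equivalent to a CW complex with one cell in each dimension, and the complexes in \eqref{eq:circle} are equivalent to its odd skeleta. Now $\vrl{S^1}{\pi}$ is contractible, since every finite subcomplex lies in a cone. The cellular boundary maps are therefore alternately zero and bijective. So the $(2l+1)$-skeleton is a homology sphere, and it is simply connected for $l\geq1$.
\end{proof}

\section{The closed complexes}\label{sect:closed}

The next argument uses descending links, in the spirit of \cite{Zaremsky}.

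\begin{theorem}\label{thm:closed}
Let $0<r<\zeta_{n-1}$. Let $W$ be obtained from $\vrq{S^n}{r}$ by deleting the anti-self-polar sets of diameter $r$, which are maximal faces. Then $\vrl{S^n}{r}\hookrightarrow W$ is a homotopy equivalence. In particular $\vrq{S^n}{r}\simeq\vrl{S^n}{r}$ if $r$ is not critical, and $\vrq{S^n}{\zeta_n}\simeq\bigvee^{\mathfrak c}S^{n+1}$.
\end{theorem}
\begin{proof}
For a face $\tau$ let $D(\tau)$ be the set of its vertices that lie at distance exactly $r$ from another vertex. Let $W_j\subseteq W$ consist of the faces with $|D(\tau)|\leq j$. Then $W_0=\vrl{S^n}{r}$. The complex $W_j$ is obtained from $W_{j-1}$ by attaching $\Delta^D*L_D$ along $\partial\Delta^D*L_D$ for each $j$-element set $D=D(\tau)$ with $\tau\in W$. Here
$$L_D=\vrl{O_D}{r},\qquad O_D=\{z\in S^n:z\text{ is at distance less than }r\text{ from every point of }D\}.$$
It suffices to show that each $L_D$ is contractible.

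The set $D$ is not anti-self-polar, so by Theorem~\ref{thm:classify} some $x\in D$ is not held. Then $O_D$ contains points arbitrarily close to $x$. Any finite subset of $O_D$ lies within distance less than $r$ of $x$, and hence of such a point. So every finite subcomplex of $L_D$ lies in a cone, as required.

For $r=\zeta_n$ we have $W\simeq S^n$, and the deleted faces are the regular simplices. Here $\eps=1$, so every basis is orthonormal and no face of $W$ is taut. The barycenter map $W\to\RR^{n+1}\setminus0$ restricts to a homotopy equivalence on the boundary of each deleted face. So continuum many $(n+1)$-cells are attached to $S^n$, each with degree $\pm1$. One of them makes the space contractible, and each of the others adds a sphere.
\end{proof}

\section{Concluding remarks}

By Example~\ref{ex:pyramid} and Theorem~\ref{thm:handles}(c), the homology of $\vrl{S^n}{r}$ changes at infinitely many scales below $\zeta_{n-1}$. Thus the first accumulation point of stationary values found in \cite{MW} is also the first accumulation point of actual transitions. Adams, Bush and Virk \cite{ABV} conjectured that the transition scales form an increasing sequence. This is true below $\zeta_{n-1}$, but for $n\geq2$ no such sequence can account for all of $(0,\pi)$.

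The natural goal is a description at every scale $r<\pi$, and for $n\geq2$ we fall short of it. Our classification cannot be extended as it stands. At $\zeta_{n-1}$ a regular simplex in an equator is pointwise extremal but not maximal, and \cite{KMW} gives a pointwise extremal antiprism in $S^2$ that is not anti-self-polar. We have also not treated \v{C}ech complexes.

Beyond $\xi_n$ we give the handles, but for $n\geq2$ we do not simplify their union to a familiar space. We expect extensive cancellation at the endpoint, and we conjecture that $\vrl{S^2}{2\pi/3}\simeq S^9$, the unit sphere in the space of spherical harmonics of degrees $1$ and $3$. We have no proof of this.

\end{document}
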